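# Algebraic independence and trivial zeros of Goss and Pellarin $L$-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $L$-series of Anderson $t$-motives and $t$-modules, and their Pellarin twists, at points where the Euler product converges $\infty$-adically. At every finite place $v$ we determine the exact order of vanishing and all algebraic relations among the leading coefficients. At $\infty$ we prove that the values are transcendental, apart from a trivial exception, and that the non-critical values are algebraically independent over the critical ones. This proves Lucas's conjecture that the order of vanishing for a $t$-module is independent of $v$. It also proves the Leopoldt non-vanishing criterion for Drinfeld modules over all Galois extensions, and the transcendence of the Huang–Papanikolas convolution values. Explicit examples show that the Leopoldt and Caruso–Gazda conjectures are false without further hypotheses.

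## 1. Introduction

Let $K=\mathbb F_q(\theta)$ have characteristic $p$, and let $k$ be its algebraic closure. For each place $v$ of $K$, fix an extension $|\cdot|_v$ to $k$, with completion $\mathbb C_v$ and with $|\theta|_\infty=q$. Transcendence is always meant over $k$.

### 1.1 Previous results

Taelman's class formula [Tae] expresses a special $L$-value as a regulator. It has been extended to deformations in a variable $T$ [ATR, CGL], to finite places [Luc], and to convolutions of Goss and Pellarin series [HP]. These formulas leave two questions open.

*What algebraic relations do the values satisfy?* Yu [Yu] proved the transcendence of the Carlitz zeta values, and of their $v$-adic analogues at integers not divisible by $q-1$. At $\infty$, the relations are known for several families of rank one [Den, CY, LP, GND]. In higher rank, transcendence is known for Drinfeld modules over $K$ [GN], and there are results for Artin twists [Ye]. At finite places, recent algebraic independence results concern gamma values [CWY, Wei] and, for $\deg v=1$, Carlitz multiple polylogarithms [Mat].

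*When does a $v$-adic value vanish?* Caruso and Gazda [CG] conjectured that, for a $t$-motive, $\operatorname{ord}_{T=1}L_v(T)/P_v(T)$ is independent of the finite place $v$. Here $P_v$ is the Euler polynomial omitted from $L_v$. Lucas [Luc, Conjecture B] stated the version for $t$-modules.

Lucas also formulated a Leopoldt conjecture (see also [Ang]). It implies that $L_v(1)\ne0$ exactly when the exponential is injective on the real Lie algebra [Luc, Theorem C]. The conjecture is known for the Carlitz module over the $v$-th cyclotomic field [ATa] and for Drinfeld modules over $\mathbb F_q[\theta]$ [Luc]. Caruso, Gazda and Lucas obtain a lower bound for the order of vanishing from a factor at infinity [CGL, Theorems 4.13–4.14].

### 1.2 Systems and their $L$-series

Put $F=k(z)$, $\sigma(f)(z)=f(z^q)$, and $\Theta=\{\theta^{q^i}:i\in\mathbb Z\}$. A **system** is a matrix $A\in\operatorname{Mat}_n(F)$ whose finite poles lie in $\Theta$. It defines a difference module $(F^n,\tau)$ by
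$$\tau y=A\sigma(y),\qquad \tau^jy=A_j\sigma^j(y),\qquad A_j=A\,\sigma(A)\cdots\sigma^{j-1}(A).$$
Identify the finite places $v$ with the monic primes of $\mathbb F_q[z]$. If $v$ has degree $d$ and a root $x$, set
$$P_v(A,T)=\det\nolimits_k\big(1-T\tau\mid (k[z]/v)^n\big)=\det\big(1-T^dA_d(x)\big),$$
$$L(A,T)=\prod_vP_v(A,T)^{-1}\in k[[T]],\qquad L_v(A,T)=P_v(A,T)L(A,T).$$

Suppose a $t$-motive has matrix $\Phi(t,\theta)$ on its maximal model. Then $A(z)=\Phi(\theta,z)$ gives the series of [CG]. Section 6 attaches systems to $t$-modules over finite extensions of $K$ and to the convolutions of [HP]. Multiplying $A$ by $(\theta-z)^{-s}$ shifts Goss's variable by the integer $s$.

Continue $L(A,T)$ meromorphically over $\mathbb C_v$ (see §3), and write
$$L(A,T)=L_v^*(A)\,(T-1)^{e_v(A)}+\text{higher terms},\qquad L_v^*(A)\in\mathbb C_v^\times .$$
Every other point $\xi\in k^\times$ is covered too, because $L(A,\xi T)=L(\xi A,T)$.

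We use the following notions.

* Let $\|\cdot\|$ be the Gauss norm on $F$ induced by $|\cdot|_\infty$. Call $A$ **convergent** if $\rho(A):=\lim_j\|A_j\|^{1/j}<1$.
* A basis of $k[z]^n$ adapted to a Jordan–Hölder flag of $(F^n,\tau)$ makes $A$ block triangular. The diagonal blocks are simple systems, called the **constituents** of $A$. A simple system is zero or invertible.
* An invertible system has a **normal form** (Lemma 1). This is an isomorphic system with the same Euler factors that is regular and invertible on $\Theta$ outside one point $\alpha$. We fix one. Let $\delta(A)$ be the codimension of $\{c\in k^n: A_Jc\text{ is regular at }\alpha\}$ for large $J$. Call $A$ **polar** if $\delta(A)>0$, that is, if its normal form has a pole at $\alpha$.
* Let $\mu(A)$ be the dimension of the space of $\tau$-fixed vectors in $k((1/z))^n$. These vectors play the role of real periods. Put
$$r_\infty(A)=\dim_k\bigcup_N\ker\big((1-\tau)^N\mid k((1/z))^n\big).$$
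* For a simple, convergent, polar $S$ we shall see that $\mu(S)\le\delta(S)$. Call $S$ **critical** if equality holds.
* Let $S^{(p^i)}$ be obtained by raising each entry of $S$ to the power $p^i$. Two simple systems are **equivalent** if one is isomorphic to such a twist of the other.

For example, the system $(\theta-z)^{-s}$ with $s\ge1$ gives the Carlitz zeta value at $s$. It has $\delta=1$, and it is critical exactly when $q-1$ divides $s$.

Isomorphic systems share almost all their Euler factors, and $L(S^{(p)},T^p)=L(S,T)^p$. So there are two elementary kinds of relation:
$$L_v^*(A)=\prod_{S\text{ constituent}}L_v^*(S),\qquad L_v^*(S')\in k^\times L_v^*(S)^{p^i}\ \text{ if } S'\cong S^{(p^i)}.\tag{1}$$
Moreover, $L(S,T)$ is a polynomial when $S$ is not polar (Proposition 4).

### 1.3 Results

**Theorem A.** *If $A$ is convergent, then for every finite place $v$*
$$\operatorname{ord}_{T=1}L_v(A,T)=e_v(A)=\sum_S r_\infty(S),$$
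*where $S$ runs over the constituents of $A$, with multiplicity.*

**Theorem B.** *Let $S_1,\dots,S_g$ be pairwise inequivalent systems that are simple, convergent and polar.*

1. *For every finite place $v$, the numbers $L_v^*(S_1),\dots,L_v^*(S_g)$ are algebraically independent.*
2. *If no $S_i$ is critical, the values $L(S_i,1)\in\mathbb C_\infty$ are algebraically independent over the field generated over $k$ by all critical values $L(S,1)$.*
3. *For any convergent $A$ and any place $v$, including $\infty$, the number $L_v^*(A)$ is transcendental unless $L(A,T)$ is a polynomial. It is transcendental whenever $\det A$ has a pole at $\theta$ and no zero in $\Theta$.*

Outside the convergent range we prove a corrected form of the Caruso–Gazda conjecture. Say that $\det S$ has *finite order* if a positive power of it equals $\sigma(g)/g$ for some $g\in F^\times$. This forces $\|\det S\|=1$.

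**Theorem C.** *Suppose no polar constituent of $A$ has determinant of finite order. Then $e_v(A)$ is the same for all finite $v$ such that $P_v(A,1)\ne0$ and $\det A$ does not vanish at any root of $v$.*

Let $K'/K$ be finite, let $O'$ be the integral closure of $\mathbb F_q[\theta]$ in $K'$, and put $K'_\infty=K'\otimes_KK_\infty$.

**Corollary D.**

1. *For every Anderson $t$-module $E$ over $O'$, the order of $L_v(E/O',T)$ at $T=1$ is independent of the finite place $v$.*
2. *Let $\phi$ be a Drinfeld module over $O'$. Suppose $K'/K$ is Galois, or is separable with Galois closure of degree prime to $p$. Then, for finite $v$, $L_v(\phi/O',1)\ne0$ if and only if $\exp_\phi$ is injective on $K'_\infty$.*
3. *For every Drinfeld module over a separable extension $K'/K$, the Goss values $L(\phi^\vee,s)$ at integers $s\ge0$ are transcendental. So are the corresponding leading coefficients at all finite places.*
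4. *For integers $s\ge 0$, the Huang–Papanikolas function $L(\mathbb E(\phi\times\psi)^\vee,s)$ takes a transcendental value at every algebraic point of the closed unit disc.*

By the $v$-adic class formula of [Luc], part 2 is the non-vanishing of the $v$-adic regulator in the analogue of the totally real case.

**Theorem E.** *Let $q\ge3$.*

1. *Let $K'=\mathbb F_q(y)$ with $\theta=y^q-y^{q-1}$. The Carlitz exponential is injective on $K'_\infty$, but $L_v(\mathsf C/O',1)=0$ for every finite $v$. Hence the Leopoldt conjecture fails for this field.*
2. *The Caruso–Gazda conjecture fails for the $t$-motive with matrix*
$$\begin{pmatrix}(t+1)/(t-\theta)&1\\-1/(t-\theta)&0\end{pmatrix}.$$

We do not determine the relations among the critical values at $\infty$, and we do not treat the constituents excluded in Theorem C.

The proof starts from a class formula that is an identity of formal series in $T$, so it can be evaluated at every place. The entries of its regulator are values of Mahler functions of $z$. The idea of treating $\theta$ as a constant in this way is due to Denis [Den]. We then show that the entries are algebraically independent, by a Kummer argument of the kind used in [Har, CP].

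## 2. Preliminaries

The map $\sigma$ is an isometry for $\|\cdot\|$. Hence $\rho$ depends only on the isomorphism class of the module. It does not increase on passing to subquotients, and it is submultiplicative on tensor products. A convergent system has $\|\det A\|<1$, so its determinant is not of finite order.

**Lemma 1.** *Every invertible system has a normal form.*

*Proof.* Choose $\alpha\in\Theta$ and $N$ so that $A$ is regular and invertible on $\Theta$ outside the points $\alpha_i=\alpha^{q^i}$, $0\le i\le N$. Write $\mathcal O_x$ for the local ring of $k[z]$ at $x$. There is a lattice $Gk[z]^n\subset F^n$ whose localization at $\alpha_i$ is $A_{N+1-i}\mathcal O_{\alpha_i}^n$ for $1\le i\le N$, and which is standard elsewhere.

Since $A\sigma(A_{N-i})=A_{N+1-i}$, the matrix $G^{-1}A\sigma(G)$ is regular and invertible at $\alpha_1,\dots,\alpha_N$. At every finite point outside $\{\alpha_0,\dots,\alpha_N\}$, both $G$ and $\sigma(G)$ are regular and invertible. So $G^{-1}A\sigma(G)$ is a normal form. ∎

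The operator $\tau$ acts on the polar parts of vectors at the roots of a prime $v$. Call $v$ **admissible** if $P_v(A,1)\ne0$ and $\tau$ fixes no nonzero polar part at $v$.

**Lemma 2.**

(a) *If $P_v(A,1)\neq0$ and $A$ is invertible at the roots of $v$, then $v$ is admissible.*

(b) *If $A$ is convergent, every finite $v$ is admissible, and the Euler product converges without zeros on $|T|_\infty\le1$.*

*Proof.* In (a), $\tau$ multiplies the maximal pole order by $q$.

In (b), the entries of $A_j$ lie in the Tate algebra $\mathbb C_\infty\langle z\rangle$. Since $A_d(x)^j=A_{dj}(x)$, the eigenvalues of $A_d(x)$ have absolute value at most $\rho(A)^d$. This gives the assertion about the product, and also $P_v(A,1)\ne0$.

By Weierstrass division, taking the polar part at $v$ does not increase the Gauss norm on $\mathbb C_\infty\langle z\rangle[1/v]$. A fixed polar part $\gamma$ therefore satisfies $\|\gamma\|\le\|A_j\|\|\gamma\|$ for all $j$, so $\gamma=0$. ∎

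Until the end of §3, $A$ is in normal form, with a pole of order $h\ge0$ at $\alpha$. Let $\operatorname{pp}$ denote the polar part at $\alpha$. Define the $k$-vector spaces
$$\mathcal P=\bigoplus_{i=1}^hk^n(z-\alpha)^{-i},\qquad H(A)=F^n/(1-\tau)F^n,$$
$$\mathcal G=\{g\in F^n:\text{ every finite pole of $g$ is a root of an inadmissible prime}\},\qquad \mathcal N=\mathcal G\oplus\mathcal P.$$
Then $\tau\mathcal G\subset\mathcal N$. If $A$ is convergent, then $\mathcal G=k[z]^n$.

**Lemma 3.** *The map $\mathcal N/(1-\tau)\mathcal G\to H(A)$ is injective.*

*Proof.* Let $g=f+A\sigma(g)$ with $g\in F^n$ and $f\in\mathcal N$. At an admissible prime the polar part of $g$ is fixed by $\tau$, so it is zero.

Suppose $g$ has a pole on an infinite orbit of $x\mapsto x^q$. At its last pole on that orbit, $\sigma(g)$ is regular. So that pole must be $\alpha$.

Let $\gamma$ be the first pole of $g$ on the orbit. Then $\gamma^{1/q}\in\Theta\setminus\{\alpha\}$, so $\sigma(g)=A^{-1}(g-f)$ is regular at $\gamma^{1/q}$. This contradicts the pole of $g$ at $\gamma$. Hence $g\in\mathcal G$. ∎

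## 3. A class formula valid at every place

Choose $J\ge1$ with $q^J\ge h$, and put $\beta=\alpha^{q^J}$. Let $f\in F^n$ be regular on $\Theta$ except for a pole of order at most $h$ at $\alpha$. Define
$$\ell(f)=\sum_{j\ge0}T^j\operatorname{pp}(\tau^jf)\in\mathcal P[[T]],\qquad \eta(f)=\sum_{j\ge0}T^j(\tau^jf)(\beta)\in k[[T]]^n,$$
and extend both maps $k(T)$-linearly. If $g$ is regular on $\Theta$, telescoping gives
$$\ell((1-T\tau)g)=0,\qquad\eta((1-T\tau)g)=g(\beta).\tag{2}$$

A function $u$ regular at $\beta$ satisfies $u(z^{q^J})\equiv u(\beta)\pmod{(z-\alpha)^{q^J}}$. Therefore
$$\ell(f)=a(f)+T^J\,b(\eta(f)),\qquad a(f)=\sum_{j<J}T^j\operatorname{pp}(\tau^jf),\qquad b(c)=\operatorname{pp}(A_Jc).\tag{3}$$
The space $B=b(k^n)\subset\mathcal P$ has dimension $\delta(A)$. It does not depend on $J$, because $A(\beta)$ is invertible.

Let $u_0$ act on $z^{-1}k[[1/z]]^n$ by applying $\tau$ and discarding the polynomial part. For large $N$, the map $u_0$ strictly increases the order of vanishing on $z^{-N}k[[1/z]]^n$. Let $\Delta(T)\in k[T]$ be the determinant of $1-Tu_0$ on the quotient by this subspace.

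Expand the elements $\pi\in\mathcal P$ at infinity, and put
$$y_\pi=(1-Tu_0)^{-1}\pi\in z^{-1}k(T)[[1/z]]^n,\qquad f_\pi=(1-T\tau)y_\pi .$$
Then $f_\pi-\pi$ is a polynomial in $z$, so $f_\pi\in k(T)\otimes\mathcal N$.

**Proposition 4.** *We have $L(A,T)=\Delta(T)\det_{\mathcal P}\big(\pi\mapsto\ell(f_\pi)\big)$. In particular, $L(A,T)=\Delta(T)$ if $h=0$.*

*Proof.* Write $A=\sum_{l\ge0}a_lz^l$ near $0$, and put $a_l=0$ for $l<0$. For a polynomial matrix, Anderson's trace formula ([And]; [BP, Chapter 8]) states that
$$L(A,T)=\det(1-Tu),\qquad u(z^{-j}c)=\sum_{i\ge1}a_{qj-i}\,c\,z^{-i}\quad(j\ge1).\tag{4}$$

We first extend (4) to our $A$. Choose $\varpi\in\mathbb C_\infty$ with $|\alpha|<|\varpi|<|\alpha|^q$. Let $\mathfrak B$ be the Banach space of vectors analytic on $|z|\ge|\varpi|$ and vanishing at infinity. We have $|a_l|\le C|\alpha|^{-l}$. So in the orthonormal basis $(\varpi/z)^i$, the $(i,j)$ block of $u$ is bounded by
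$$C\,(|\alpha|/|\varpi|)^i\,(|\varpi|/|\alpha|^q)^j.$$
Thus $u$ is completely continuous. It is also the norm limit of the operators attached to the truncations of $A$. By continuity of Fredholm determinants [Ser], formula (4) holds for $A$.

For $y=z^{-j}c$, the vector $uy$ is the polar part of $\tau y$ at $0$. Partial fractions give $u=u_0-\operatorname{pp}\circ\tau$ on such vectors. The finite-rank map $\operatorname{pp}\circ\tau$ is continuous on $\mathfrak B$, since it depends only on a finite jet at $\alpha^q$. So the identity holds on all of $\mathfrak B$. For small $|T|$ we obtain
$$L(A,T)=\Delta(T)\det\nolimits_{\mathcal P}\big(\pi\mapsto\pi+T\operatorname{pp}(\tau y_\pi)\big).$$

Finally, $y_\pi=\sum_jT^ju_0^j\pi$ lies in $F^n[[T]]$, where it equals $\sum_jT^j\tau^jf_\pi$. Hence
$$\ell(f_\pi)=\operatorname{pp}(y_\pi)=\pi+T\operatorname{pp}(\tau y_\pi).\qquad∎$$

Put $\varepsilon=T-1$ and $R=k[T]_{(\varepsilon)}$. A bar denotes reduction modulo $\varepsilon$. As $J$ grows, $\beta$ approaches the set of roots of $v$ in $\mathbb C_v$ for finite $v$, and approaches infinity in $\mathbb C_\infty$.

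**Lemma 5.** *Let $f\in R\otimes\mathcal N$, and assume one of the following.*

(a) *The place $v$ is admissible, and $\bar y\in\prod_{v(x)=0}k[[z-x]]^n$ is the unique solution of $(1-\tau)\bar y=\bar f$.*

(b) *We have $v=\infty$, and $f=(1-T\tau)y$ with $y\in R((1/z))^n$.*

*Then $\bar y$ has coefficients in a finite extension of $K$ and, for large $J$, converges $v$-adically at $\beta$. The series $\eta(f)$ is $v$-adically meromorphic and is regular at $T=1$, with value $\bar y(\beta)$.*

*Proof.* We choose $g\in R\otimes F^n$, regular on $\Theta$, and put $f'=f-(1-T\tau)g$.

In case (a), $P_v(A,T)\in R^\times$. So there is a polynomial $g$ for which $f'$ vanishes at the roots $x$ of $v$. Clear the denominators in $T$. On small discs around the roots, each $T$-coefficient of $\tau^jf'$ is then bounded by $C^{j+1}|z-x|_v^{q^j}$.

In case (b), let $g$ be a truncation of $y$ such that $f'$ vanishes at infinity to an order greater than the pole order of $A$ there. For large $|z|$, the corresponding bound is $C^{j+1}|z|_\infty^{-q^j}$.

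In both cases $\eta(f')$ is an entire series times an element of $R^\times$. By (2), $\eta(f)=g(\beta)+\eta(f')$. The local solution is $\bar y=\bar g+\sum_j\tau^j\bar f'$, and all the assertions follow. ∎

The same estimate at $T=1$ shows that every fixed vector in $k((1/z))^n$ converges near infinity and has coefficients in a finite extension of $K$. Allowing $g$ to have coefficients in $k(T)$ shows that each $\eta(f_\pi)$, and hence $L(A,T)$, is meromorphic at every place.

## 4. Algebraic independence of the regulator entries

We use the following analogue of Nishioka's theorem.

**Theorem (Fernandes [Fer]).** *Let $K_1$ be a finite extension of $K$, and let $D\ge2$ be an integer. Let $\mathbf f\in K_1[[u]]^m$ converge $v$-adically near $0$ and satisfy $\mathbf f(u^D)=M(u)\mathbf f(u)$ with $M\in\mathrm{GL}_m(K_1(u))$. Let $\xi\in k$ satisfy $0<|\xi|_v<1$, and suppose no $\xi^{D^j}$ with $j\ge0$ is a pole of $M$ or $M^{-1}$. Then*
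$$\operatorname{trdeg}_kk(\mathbf f(\xi))=\operatorname{trdeg}_{k(u)}k(u)(\mathbf f).$$

In [Fer] this is stated for the infinite place of a rational function field. The case of finite $v$ follows by regarding $K$ as a finite extension of $\mathbb F_q(1/v(\theta))$. The condition on $\xi$ holds for all sufficiently small $\xi\ne0$.

**Proposition 6.** *Let $S_1,\dots,S_g$ be pairwise inequivalent, simple, invertible systems whose determinants have infinite order. For each $i$, let $f_{i1},\dots,f_{im_i}$ have $k$-linearly independent classes in $H(S_i)$. Fix $v$, and let $y_{ij}$ be local solutions of $(1-\tau)y_{ij}=f_{ij}$ as in Lemma 5.*

*If $v=\infty$, let $w$ be any finite family of fixed Laurent vectors of simple invertible systems. Otherwise let $w$ be empty.*

*Then, for $\beta$ sufficiently far along $\Theta$, the coordinates of all the $y_{ij}(\beta)$ are algebraically independent over $k(w(\beta))$.*

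*Proof.* It suffices to prove that the coordinates of the $y_{ij}$ are algebraically independent over $F(w)$. Indeed, we can then apply Fernandes's theorem to the families $(1,w,y)$ and $(1,w)$ and subtract. For finite $v$, use $u=z-x$ and $D=q^{\deg v}$, where $x$ is the root of $v$ near $\beta$. For $v=\infty$, use $u=1/z$ and $D=q$, after multiplying $w$ and $y$ by a power of $u$.

*Step 1: the Galois groups are smooth.* Let $\mathcal C$ be the category of difference modules over $F$ with invertible matrix. It is a rigid abelian tensor category with $\operatorname{End}(\mathbf 1)=k$, and it has a fibre functor over $F$. Since $k$ is algebraically closed, every finitely generated tensor subcategory is equivalent, through a fibre functor $\omega$, to the representations of an affine $k$-group scheme $G$ of finite type [Del, 6.20].

The twist $M\mapsto M^{(p)}$ is an autoequivalence of $\mathcal C$. To see this, note that the $q$-th power map of $F$ is the composite of $\sigma$ with an automorphism. Pullback by $\sigma$ is isomorphic to the identity through $\tau$. So a power of the twist is an equivalence, and hence the twist is one.

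The object $M^{(p)}$ is the image of the symmetric tensors in $\operatorname{Sym}^pM$. So $\omega$ carries it to the Frobenius twist of $\omega(M)$. Thus pullback along the Frobenius morphism $G\to G^{(p)}$ is fully faithful, with image closed under subobjects. By [DM, Proposition 2.21], this morphism is faithfully flat. Therefore $G$ is reduced, and so it is smooth.

*Step 2: the translation subgroup.* Put $M=\bigoplus_iS_i^{m_i}$ and $f=(f_{ij})\in M$. Let $N$ be the direct sum of the simple systems to which the members of $w$ belong. Form the extension $X=M\oplus Fe$ with $\tau e=e+f$.

Let $G$ be the group of $X\oplus N$, and let $G_0$ be the group of $M\oplus N$. The kernel $V$ of $G\to G_0$ is a $G_0$-stable subgroup scheme of the vector group $\omega(M)$. It acts by translations on the affine space $\mathbb A\subset\omega(X)$ lying over $1\in\omega(\mathbf 1)$. We claim that $V=\omega(M)$.

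Suppose not. Then a nonzero additive polynomial on $\omega(M)$ vanishes on $V$. The additive polynomials vanishing on $V$ form a $G_0$-submodule of
$$\bigoplus_{\nu\ge0}\ \bigoplus_i\ \big(\omega(S_i^\vee)^{(p^\nu)}\big)^{m_i}.$$
The modules $S_i^{(p^\nu)}$ are simple by Step 1. They are pairwise non-isomorphic: for different $i$ this follows from inequivalence, and for fixed $i$ it follows because $\det S_i$ has infinite order.

Choose a simple submodule of the polynomials vanishing on $V$. It lies in a single isotypic component. Since $k$ is perfect, it consists of the $p^\nu$-th powers of the linear forms that factor through some nonzero map $c:M\to S_i$.

Let $X'$ be the pushout of $X$ along $c$. Its class in $H(S_i)$ is a nontrivial combination $\sum_jc_jf_{ij}$, so $X'$ does not split. On the other hand, $V$ acts trivially on $\omega(X')^{(p^\nu)}$. This twist is therefore a representation of $G_0$.

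The smooth group $G_0$ has a faithful semisimple representation, so $G_0^\circ$ is reductive. Its radical $Z$ is a torus normal in $G_0$. The $Z$-invariants of the simple module $\omega(S_i)^{(p^\nu)}$ are either zero or everything. In the second case $G_0^\circ$ would act trivially on the determinant, which would then have finite order. So the invariants are zero.

Taking $Z$-invariants now splits $X'^{(p^\nu)}$. By Step 1, $X'$ splits too. This contradiction proves the claim.

*Step 3: the ideal of relations.* Consider $F[Y,W]=\operatorname{Sym}(X^\vee\oplus N^\vee)/(e^\vee-1)$. The vector $(y+e,w)$ is fixed by $\tau$. So the ideal $I$ of polynomials vanishing at $(y,w)$ is stable under $\tau$.

Its image under $\omega$ is a $G$-stable ideal of functions on $\mathbb A\times\omega(N)$. By Step 2, that ideal is stable under all translations of $\mathbb A$. It is therefore generated by functions on $\omega(N)$. Hence $I$ is generated by $I\cap F[W]$. For $v=\infty$ this is the required independence.

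For finite $v$ we obtain $\bigcap_xI_x=I=0$, where $I_x$ is the ideal of relations in $k((z-x))$. Since $F[Y]$ is a domain, some $I_x$ is zero. The map $\tau$ embeds $I_{x^q}$ in $I_x$, so every $I_x$ is zero. ∎

## 5. Proofs of Theorems A, B and C

Let $S$ be a simple system in normal form whose determinant has infinite order. Assume it has at least one admissible prime. We use the notation of §§2–3 for $S$, and write $\doteq$ for equality up to $R^\times$.

### 5.1 Finite places

Put
$$Q=(R\otimes\mathcal N)/(1-T\tau)(R\otimes\mathcal G).$$
By (2), $\ell$ factors through $Q$. By Lemma 3, $Q/\varepsilon Q$ embeds in $H(S)$.

The module $Q$ is torsion-free. Indeed, if $\varepsilon f=(1-T\tau)g$, then $\bar g$ is a rational fixed vector. It is zero because $S$ is simple and nontrivial. So $g$ is divisible by $\varepsilon$.

For a free submodule $X\subset Q$ of rank $m=\dim\mathcal P$, let $\operatorname{Reg}(X)$ be the determinant of $\ell$ on a basis of $X$.

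On $\mathcal Y=z^{-1}R[[1/z]]^n$, the map $1-Tu_0$ is injective, and its cokernel has length $\operatorname{ord}_\varepsilon\Delta$. Put
$$\Lambda=(R\otimes\mathcal P)\cap(1-Tu_0)\mathcal Y,$$
and let $\lambda\le\operatorname{ord}_\varepsilon\Delta$ be its colength in $R\otimes\mathcal P$. Let $U\subset Q$ consist of the classes of the $f_\pi$ with $\pi\in\Lambda$. This is our version of the deformed unit module of [ATR]. Since $L(S,T)\neq0$, Proposition 4 shows that $U$ is free of rank $m$ and that
$$L(S,T)\doteq\varepsilon^{\operatorname{ord}_\varepsilon\Delta-\lambda}\operatorname{Reg}(U).\tag{5}$$

Let $U'$ be the saturation of $U$ in $Q$. For a finitely generated $X$ with $U\subset X\subset U'$, we have
$$\operatorname{Reg}(U)\doteq\varepsilon^{\operatorname{length}(X/U)}\operatorname{Reg}(X).$$
At an admissible place, $\operatorname{Reg}(X)$ is regular at $T=1$ by Lemma 5. So these lengths are bounded, and $U'$ is free of rank $m$.

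By (3), reducing $\ell$ modulo $B$ gives an $R$-linear map
$$U'\longrightarrow R\otimes(\mathcal P/B).$$
Because $\operatorname{Reg}(U')\ne0$, its cokernel has finite length $\kappa$, and its kernel is a direct summand of rank $\delta=\delta(S)$. Let $f_1,\dots,f_\delta$ represent a basis of this kernel. Then
$$L(S,T)\doteq\varepsilon^{e}\det\nolimits_B\big(\ell(f_1),\dots,\ell(f_\delta)\big),\qquad e=\operatorname{ord}_\varepsilon\Delta-\lambda+\operatorname{length}(U'/U)+\kappa.\tag{6}$$
Nothing in (6) depends on a choice of place.

Now let $v$ be admissible. By (3) and Lemma 5, the columns of the determinant have $v$-adic values
$$\overline{a(f_i)}+b(\bar y_i(\beta))$$
at $T=1$. The classes of the $\bar f_i$ are independent in $H(S)$, because the $f_i$ form a basis of a saturated submodule of $Q$. The map $b:k^n\to B$ is onto. By Proposition 6, the $\delta^2$ entries of this matrix are algebraically independent.

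The determinant is therefore nonzero, and
$$e_v(S)=e\quad\text{for every admissible }v.$$
Applying this to the polar constituents, with Lemma 2(a), proves **Theorem C**.

Next apply Proposition 6 to $S_1,\dots,S_g$ together. The numbers $L_v^*(S_i)$ are nonzero algebraic multiples of determinants in disjoint sets of algebraically independent entries. With Lemma 2(b), this proves **Theorem B(1)**.

### 5.2 The order of vanishing

Now let $S$ be convergent, so that $\mathcal G=k[z]^n$. By Lemma 5(b), $\ell$ is $\infty$-adically regular at $T=1$ on $U$. By Lemma 2, $L(S,1)\ne0$ in $\mathbb C_\infty$. Hence (5) forces
$$\lambda=\operatorname{ord}_\varepsilon\Delta,\qquad\operatorname{Reg}(U)(1)\ne0\ \text{ in }\mathbb C_\infty.\tag{7}$$

The second assertion shows that $U\to R\otimes(\mathcal P/B)$ is onto modulo $\varepsilon$, and hence onto. So $\kappa=0$.

The first assertion says that $\mathcal Y=R\otimes\mathcal P+(1-Tu_0)\mathcal Y$. Put $\Omega=R((1/z))^n$ and $C=\Omega/(1-T\tau)\Omega$. Expansion at infinity then gives an exact sequence
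$$0\to U\to Q\to C\to0.\tag{8}$$
To check exactness in the middle, suppose $f=(1-T\tau)y$ with $y\in\Omega$. Removing the polynomial part of $y$ does not change the class of $f$ in $Q$. After this removal, $f=f_\pi$ with $\pi=\operatorname{pp}(f)\in\Lambda$.

Thus $U'/U$ is the torsion submodule of $C$. The map $1-T\tau$ is injective on $\Omega$. Indeed, it is bijective on $z^{-N}R[[1/z]]^n$ for large $N$, and on the quotient one looks at the lowest power of $T$. The snake lemma gives
$$C[\varepsilon^N]\cong\ker\big(1-T\tau\mid\Omega/\varepsilon^N\Omega\big).$$

Write an element of $\Omega/\varepsilon^N\Omega$ as $\sum_{i<N}w_i(T^{-1}-1)^i$ with $w_i\in k((1/z))^n$. It lies in this kernel exactly when $(1-\tau)w_0=0$ and $(1-\tau)w_i=-w_{i-1}$ for $i\ge1$. Hence, as $k$-vector spaces,
$$C[\varepsilon^N]\cong\ker\big((1-\tau)^N\mid k((1/z))^n\big).\tag{9}$$

So $e=\operatorname{length}(U'/U)=r_\infty(S)$. A zero constituent has $L=1$ and $r_\infty=0$. Summing over the constituents, and using $P_v(A,1)\ne0$, proves **Theorem A**.

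### 5.3 The infinite place

Keep $S$ convergent. Let $U_0$ be the kernel of the surjection $U\to R\otimes(\mathcal P/B)$. By (5) and (7), $L(S,T)\doteq\det_B(\ell|U_0)$.

By (8) and (9), the kernel of $U/\varepsilon U\to Q/\varepsilon Q$ has dimension $\mu=\mu(S)$. It lies in $U_0/\varepsilon U_0$, since $\ell$ modulo $B$ is defined on all of $Q$. In particular $\mu\le\delta$.

Choose a basis $f_i=(1-T\tau)y_i$ of $U_0$ whose first $\mu$ members span that kernel. After subtracting polynomials from the $y_i$, we may assume $\bar f_i=0$ for $i\le\mu$. Then $w_i=\bar y_i$ is a fixed vector for $i\le\mu$, and the remaining $\bar f_i$ are independent in $H(S)$. Lemma 5(b) gives, for some $c\in k^\times$,
$$L(S,1)=c\,\det\nolimits_B\Big(\big(b(w_i(\beta))\big)_{i\le\mu},\ \big(\overline{a(f_i)}+b(\bar y_i(\beta))\big)_{i>\mu}\Big).\tag{10}$$

**Proof of B(2).** Let $w$ collect the fixed vectors occurring in (10) for $S_1,\dots,S_g$ and for any finite set of critical systems. The values of those critical systems lie in $k(w(\beta))$.

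By Proposition 6, the entries of all the remaining columns are algebraically independent over this field. Each $S_i$ has at least one such column, and $L(S_i,1)$ is a nonzero multilinear form in its own columns. So the $L(S_i,1)$ are algebraically independent over $k(w(\beta))$. ∎

**Proof of B(3).** If $A$ has no polar constituent, then $L(A,T)$ is a polynomial. Otherwise (1) gives
$$L_v^*(A)\in k^\times\prod_iL_v^*(S_i)^{n_i},$$
where the product is nonempty, each $n_i\ge1$, and the $S_i$ are polar and pairwise inequivalent. Parts (1) and (2) finish the proof unless $v=\infty$ and every $S_i$ is critical.

In that case (10) gives $L(A,1)=P(w(\beta))$, where $P$ is homogeneous of positive degree over $k$, and $w$ is a fixed vector of a convergent module $N$. Let $I\subset F[W]$ be the prime ideal of relations of $w$.

Every element of $I$ vanishes at $W=0$. To see this, note that the part $I_{\le j}$ of degree at most $j$ embeds in $\bigoplus_{i=1}^j\operatorname{Sym}^iN^\vee$. This module has no trivial subquotient, because $\rho(N^{\otimes i})<1$. So the morphism $I_{\le j}\to F$ given by the constant term is zero.

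The geometric components of the variety of $I$ are conjugate over $F$, so they all contain the origin. Spread this variety out over the $z$-line. For all but finitely many $\beta$, each component of the fibre at $\beta$ contains the origin and has dimension $\operatorname{trdeg}_FF(w)$.

By Fernandes's theorem, for $\beta$ far along $\Theta$, the point $w(\beta)$ is generic in one of these components. If $P(w(\beta))=c'\in k$, then $c'=P(0)=0$. This contradicts $L(A,1)\ne0$.

For the last assertion of B(3), consider
$$\sum_{i\in\mathbb Z}q^i\operatorname{ord}_{z=\theta^{q^i}}(\det A).$$
This sum is an isomorphism invariant, because $\operatorname{ord}_x\sigma(g)=q\operatorname{ord}_{x^q}g$. It is additive over constituents, and it is nonnegative for non-polar ones. Under the stated hypothesis it is negative, so $A$ has a polar constituent. ∎

## 6. Proof of Corollary D

**Part 1.** Let $E$ have dimension $d$, with $E_\theta=\sum_{i=0}^rE_i\mathrm{Frob}_q^i$. On $\mathfrak O=k\otimes_{\mathbb F_q}O'$ put $z=1\otimes\theta$ and $\sigma=1\otimes\mathrm{Frob}_q$. We keep the name $\theta$ for $\theta\otimes1$, and regard the $E_i$ as matrices over $1\otimes O'$.

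Put $C_i=(\theta-E_0)^{-1}E_i$. Since $E_0-z$ is nilpotent, the only finite pole of $C_i$ is $z=\theta$. On $r$-tuples of $d$-vectors define
$$\tau(y_1,\dots,y_r)=\Big(\sum_{i=1}^rC_i\sigma y_i,\ \sigma y_1,\dots,\sigma y_{r-1}\Big).$$
An $\mathbb F_q[\theta]$-basis of $O'$ turns this into a system $A_E$ with entries in $K(z)$.

We have $\|C_i\|\le q^{-1}$, so $\|(A_E)_r\|\le q^{-1}$ and $A_E$ is convergent. Block elimination on $(\mathfrak O/v)^{dr}$ gives
$$P_v(A_E,T)=\frac{\det\big(\theta-\sum_{i\ge0}T^iE_i\sigma^i\mid(\mathfrak O/v)^d\big)}{\det\big(\theta-E_0\mid(\mathfrak O/v)^d\big)}.$$
This is the inverse of the local factor in [Luc]. So $L_v(A_E,T)=L_v(E/O',T)$, and Theorem A proves part 1.

**Part 2.** We first recall why $\mu(A_E)>0$ exactly when $\exp_E$ has a nonzero period in $(K'_\infty)^d$.

The fixed space of $A_E$ is defined over $K$. By the recursion for its coefficients, it has a basis with coefficients in $\mathbb F_q[\theta]$. Rename $(\theta,z)$ as $(t,\theta)$. Such a fixed vector becomes a series $\sum_jx_jt^j$ with
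$$x_j\in(K'_\infty)^d,\qquad x_j\to0,\qquad E_\theta(x_0)=0,\qquad E_\theta(x_{j+1})=x_j.$$
Because $\exp_E$ is invertible near $0$, these are exactly the Anderson generating functions $x_j=\exp_E(E_0^{-j-1}\lambda)$ of the periods $\lambda\in(K'_\infty)^d$.

By Theorem A, $L_v(\phi/O',1)=0$ exactly when some constituent of $A_\phi$ has a nonzero fixed vector. A nonzero fixed vector of $A_\phi$ gives one in some constituent. For the converse, it suffices to show that every constituent embeds in $A_\phi$.

Over $K(z)$, the module $N$ of $A_\phi$ is the restriction of scalars of the dual $M$ of the rational motive of $\phi$. The module $M$ is simple over every finite extension of $K'$, since nonzero left ideals of the twisted polynomial ring have finite codimension. We claim that every simple subquotient $N'$ of $N$ embeds in $N$.

* If the Galois closure has degree prime to $p$, then $N$ becomes a direct sum of conjugates of $M$ over that closure. Averaging projectors shows that $N$ is semisimple.
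* If $K'/K$ is Galois, the base change of $N'$ to $K'$ is a sum of conjugates of $M$. Its isomorphism class is Galois invariant, so it has $M$ as a quotient. Adjunction gives $N'\hookrightarrow N$.

It remains to extend the constants from $K$ to $k$. Take a simple submodule $S\subset k\otimes_KN'$. It descends to a submodule $S_1\subset K_1\otimes_KN'$ for some finite normal extension $K_1/K$.

Regarded over $K(z)$, the module $S_1$ is a direct sum of copies of $N'$. Also, $k\otimes_KS_1$ has a filtration whose quotients are $\operatorname{Aut}(k/K)$-conjugates of $S$. So every constituent of $k\otimes_KN'$ is a conjugate of $S$, and hence embeds in $k\otimes_KN'$. This proves part 2.

**Part 3.** Choose a model of $\phi$ over $O'$. Up to finitely many Euler factors, the relevant system is $(\theta-z)^{-s}A_\phi$, which is convergent. Since $K'/K$ is separable, its determinant is a nonzero element of $\mathbb F_q[z]$ times a negative power of $\theta-z$. Apply Theorem B(3).

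**Part 4.** Let $\phi$ and $\psi$ be as in [HP], of ranks $r$ and $r'$. Let $\Gamma_\phi(t,\theta)$ and $\Gamma_\psi(t,\theta)$ be the companion matrices of their motives. Note that $A_\phi=\Gamma_\phi(\theta,z)^{-1}$. For $\zeta\in k$ with $|\zeta|_\infty\le1$, put
$$A=(\theta-z)^{-s}\,\Gamma_\phi(\theta,z)^{-1}\otimes\Gamma_\psi(\zeta,z)^{\mathsf T}.$$
By the formulas for the Frobenius polynomials in [HP, §5.1], $L(A,1)$ is the value at $\zeta$ of $L(\mathbb E(\phi\times\psi)^\vee,s)$.

The second tensor factor has norm at most $1$, so $A$ is convergent. Up to a nonzero constant,
$$\det A=(\theta-z)^{-r'(1+rs)}(\zeta-z)^r,$$
and $\zeta\notin\Theta$. Apply Theorem B(3). ∎

## 7. Proof of Theorem E

**Part 1.** Here $O'=\mathbb F_q[y]$, and $K'_\infty=\mathbb F_q((1/y))$ has value group $q^{\mathbb Z/q}$. The nonzero Carlitz periods have absolute values in $q^{q/(q-1)+\mathbb Z}$. For $q\ge3$ these two sets are disjoint, so the exponential is injective.

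The associated module is $k(y)$, with $z=y^q-y^{q-1}$ and $\tau=(\theta-z)^{-1}\sigma$. The element $u=1/y$ satisfies $\sigma(u)=(1-u)/z$. The basis $1,u,\dots,u^{q-1}$ therefore makes $\tau$ triangular, with diagonal entries $(-z)^{-i}(\theta-z)^{-1}$.

For $i=q-2$ this entry is $z^{1-q}(1-\theta/z)^{-1}$. The corresponding constituent has the fixed vector
$$z\prod_{j\ge0}\big(1-\theta z^{-q^j}\big)^{-1}\in k((1/z)).$$
By Theorem A, $L_v(\mathsf C/O',1)=0$ for every finite $v$. By [Luc, Theorem C(2)], the equality of ranks predicted by the Leopoldt conjecture fails.

**Part 2.** The motive has good reduction everywhere. Its system is
$$A(z)=\begin{pmatrix}(\theta+1)/(\theta-z)&1\\-1/(\theta-z)&0\end{pmatrix},\qquad\det(1-A(z))=\frac{-z}{\theta-z}.$$
Each $L_v(A,T)$ is $v$-adically entire [CG]. At the place $\theta-1$ we have $P_v(A,1)\neq0$, so $e_v(A)\ge0$.

At the place $\theta$ we have $P_v(A,T)=(1-T)(1-T/\theta)$. The other Euler factors are $\theta$-integral, and they do not change when $A$ is multiplied by $z^{q-1}$. Hence $L_v(A,T)$ is congruent modulo $\theta$ to the $L$-series of
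$$\begin{pmatrix}-z^{q-2}&z^{q-1}\\z^{q-2}&0\end{pmatrix}.$$
Here we use that this matrix vanishes at $z=0$ for $q\ge3$, so its Euler factor there is $1$.

For this matrix, the operator $u$ in (4) raises the order of vanishing of $z^{-j}c$ for $j\ge2$. On the coefficient of $z^{-1}$ it acts by the nilpotent matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. So $L_v(A,T)\equiv1\pmod\theta$, and $L_v(A,1)\ne0$.

Thus $e_v(A)=-1$ at the place $\theta$, while $e_v(A)\ge0$ at the place $\theta-1$. ∎
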